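\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PSL}{\mathrm{PSL}(2,\mathbb{Z})}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{Statistics of finite index subgroups of braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the asymptotic subgroup growth of all pure braid groups and of the braid groups on at least $600$ strands. In both cases, almost all subgroups of index at most $n$ are pulled back from a free product of two cyclic groups. We use this to find the limits of random finite covers of configuration spaces of the plane. Along the way, we describe all subgroups of index less than $2^{m/16}$ in the braid group on $m\geq 600$ strands.
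\end{abstract}

\maketitle

\section{Introduction}

It goes back to M.~Hall \cite{Hall} that the free group $F_2$ has asymptotically $n\cdot n!$ subgroups of index $n$. Braid groups on three or more strands have finite index subgroups that surject onto $F_2$, so their subgroups are factorially numerous as well. This paper is about two questions: how many subgroups of a given index does a braid group have, and what does a typical one look like?

Let $B_m$ be the braid group on $m$ strands and $P_m$ the pure braid group. These are the fundamental groups of the spaces of unordered and of ordered configurations of $m$ points in $\mathbb{C}$, so our questions also concern the finite covers of these spaces.

Many subgroups can be produced by forgetting points. For each four-element set $S\subset\{1,\ldots,m,\infty\}$, the cross ratio of the points labelled by $S$ maps the ordered configuration space to $\mathbb{C}\setminus\{0,1\}$. This gives an epimorphism
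\[ \Phi_S:P_m\longrightarrow F_2, \qquad L_S:=\ker(\Phi_S).\]
For $I\subset[m]=\{1,\ldots,m\}$, let $W_I\leq B_m$ consist of the braids whose permutation preserves $I$. If $|I|=m-3$, deleting the strands in $I$ and dividing by the centre gives an epimorphism
\[ \Psi_I:W_I\longrightarrow B_3\longrightarrow \PSL\simeq \Z/2*\Z/3, \qquad L_I:=\ker(\Psi_I).\]
We will show that the preimages of subgroups under these maps outnumber all other subgroups.

\subsection{Subgroup growth}

We write $a_n(\Gamma)$ for the number of index $n$ subgroups of a group $\Gamma$ and $s_n(\Gamma)=\sum_{k\leq n}a_k(\Gamma)$. For pure braid groups we prove:

\begin{theorem}\label{thm_pure}
For every $m\geq 3$ there is an $\varepsilon>0$ such that all but $O\big((n!)^{1-\varepsilon}\big)$ of the index $n$ subgroups of $P_m$ contain one of the groups $L_S$. Moreover, as $n\to\infty$,
\[ a_n(P_m)\sim\binom{m+1}{4}\cdot n\cdot n!. \]
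\end{theorem}

For full braid groups, the answer depends on the arithmetic of $n$:

\begin{theorem}\label{thm_braid}
Let $m\geq 600$ and $N=\binom{m}{3}$. There is a $C>0$ such that all but at most $C^n n^{n/(12N)}$ of the index $n$ subgroups $H\leq B_m$ satisfy $L_I\leq H\leq W_I$ for some $I$ with $|I|=m-3$. Moreover, as $k\to\infty$,
\[ a_{Nk}(B_m)\sim \frac{N}{\sqrt{12\pi e^{1/2}}}\cdot k^{1/2}\cdot\exp\left(k^{1/2}+k^{1/3}\right)\cdot\left(\frac{k}{e}\right)^{k/6}, \]
and
\[ \lim_{n\to\infty}\frac{\log s_n(B_m)}{n\log n}=\frac{1}{m(m-1)(m-2)}. \]
\end{theorem}

The index of $W_I$ is $N$. So for $n$ not divisible by $N$ only the exceptional subgroups remain, and $\log a_n(B_m)/(n\log n)$ does not converge.

Some lower bound on $m$ is needed. The epimorphism $B_4\to B_3$ lets us keep four strands instead of three, and $\binom m4\leq\binom m3$ for $4\leq m\leq 7$, so the theorem is false for these $m$. We do not determine the subgroup growth of $B_m$ for $4\leq m<600$.

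\subsection{Subgroups of small index}

The proof of Theorem \ref{thm_braid} also gives information at the other end of the scale. For $I\subset[m]$, let $M_I$ be the subgroup generated by the elements $\sigma\tau^{-1}$, where $\sigma$ and $\tau$ are positive half twists along arcs with both ends in $I$. This is a normal subgroup of $W_I$. If $|I|=m-j\geq4$, the quotient $Q_j=W_I/M_I$ is an extension of $B_j$ by $\Z^{j+1}$ (Lemma \ref{lem_generators}).

\begin{theorem}\label{thm_small}
Let $m\geq 600$ and $n<2^{m/16}$. Every index $n$ subgroup $H\leq B_m$ satisfies $M_I\leq H\leq W_I$ for a unique set $I$ with $|I|>5m/6$. Hence
\[ a_n(B_m)=\sum_{\substack{0\leq j<m/6\\ \binom mj\,\mid\, n}}\binom mj\cdot a_{n/\binom mj}(Q_j). \]
\end{theorem}

For instance, $Q_0=\Z$ and $Q_1=\Z^2$. So if $n<\binom m2$, then $a_n(B_m)$ equals $1+m\sum_{d\mid (n/m)}d$ when $m$ divides $n$, and $1$ otherwise.

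\subsection{Random subgroups and covers}

A uniformly random index $n$ subgroup is an invariant random subgroup (IRS), that is, a conjugation invariant probability measure on the space of subgroups. Weak-* convergence of these measures is the algebraic form of Benjamini--Schramm convergence of the corresponding random covers. We write $b_k$ for the real Betti numbers.

\begin{theorem}\label{thm_random}\leavevmode
\begin{itemize}
\item[(a)] Let $m\geq3$ and let $H_n$ be a uniformly random index $n$ subgroup of $P_m$. As $n\to\infty$, $H_n$ converges as an IRS to the uniform measure on the $\binom{m+1}4$ groups $L_S$. With probability tending to $1$,
\[ \sum_k b_k(H_n)\,t^k=(1+t)\big(1+(n+1)t\big)\prod_{j=3}^{m-1}(1+jt). \]
\item[(b)] Let $m\geq600$ and let $H_n$ be a uniformly random index $n$ subgroup of $B_m$. As $n\to\infty$ through multiples of $\binom m3$, $H_n$ converges as an IRS to the uniform measure on the $\binom m3$ groups $L_I$, and
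\[ \frac{b_1(H_n)}{n}\longrightarrow\frac1{m(m-1)(m-2)}\quad\text{in probability.} \]
\end{itemize}
\end{theorem}

So the limit is not deterministic, and the random covers never approach the universal cover.

\subsection{The structure of the proofs}

We start from the method that Baker and Petri \cite{BP} used for torus knot groups, one of which is $B_3$. A subgroup that does not contain the centre has at most half the index in the quotient, and factorial growth makes such subgroups negligible. Counts and statistics can therefore be imported from a free product of cyclic groups.

Lemma \ref{lem_extension} is their argument, and it handles polycyclic kernels. The kernels $L_S$ and $L_I$ contain free groups, which can act transitively, so that nothing is lost from the index. Our work consists of showing that such actions are negligible too. We measure an action by the numbers of orbits of suitable subgroups: a generator that normalises a subgroup with few orbits has few possible images.

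For $P_m$ (Section \ref{sec_pure}), we add the Artin generators one at a time. The resulting bounds telescope to $C^nn^{2n}$ homomorphisms $P_m\to S_n$, which is the count for $F_2$. We then improve the bound on the support of a central twist, again by passing to a quotient of at most half the size. The improvement applies to every action in which all the point pushing subgroups act without fixed points.

For $B_m$ (Section \ref{sec_braid}), we prove a dichotomy. Either some $M_I$ with $I$ large has a fixed point, or the number of orbits of the braid group on half of the strands is an exponentially small fraction of $n$. In the first case the subgroup essentially comes from one of the groups $Q_j$, and $j=3$ dominates. In the second case there are very few possibilities. Theorem \ref{thm_random} is deduced in Section \ref{sec_random}.

\subsection{Notes and references}

The standard reference on subgroup growth is \cite{LS}. Asymptotic formulas for free products of finite groups are due to Newman \cite{Newman} and M\"uller \cite{Muller}. The group $B_3$ is covered by \cite{BP}, and $P_3\simeq\Z\times F_2$ is elementary.

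Baik, Petri and Raimbault \cite{BPR} pose the general problem of computing the growth rate at the scale $n\log n$, and solve it for right-angled Artin groups. The rate for $P_4$ follows from their theorem, because $P_4$ modulo its centre is a quotient of the right-angled Artin group of the pentagon. We are not aware of an earlier asymptotic formula for $P_m$ or $B_m$ with $m\geq4$, nor of a determination of the rate in any of the other cases. Bounding the number of choices for a generator by the orbits of its neighbours is an idea from \cite{BPR}. It has a counterpart in the theory of cost and rank gradient \cite{Gaboriau,AGN}.

The study of permutation representations of $B_m$ was started by Artin \cite{Artin}, who treated degree $m$. Lin \cite{Lin} classified them up to degree $2m$. For large $m$, Theorem \ref{thm_small} replaces this linear range by an exponential one. Commuting subgroups have been used before to obtain exponential lower bounds on finite quotients of braid groups \cite{CKLP}, and Lemma \ref{lem_smallorbit} is in that spirit. The smallest non-cyclic quotients were found by Kolay \cite{Kolay}.

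\section{Preliminaries}

We write $f\lesssim g$ if $f\leq C^ng$ for all $n\geq1$, where $C$ depends only on the groups involved (in particular, it may depend on $m$). Thus polynomial factors can be ignored, and $n!\leq n^n\lesssim(n-1)!$. Groups act on the left. A subgroup \emph{moves} a point if one of its elements does. The commutator subgroup of $G$ is denoted by $G'$.

\subsection{Subgroup growth}

The number of transitive homomorphisms $\Gamma\to S_n$ is $(n-1)!\,a_n(\Gamma)$. So if $\Gamma$ has $d$ generators, then
\begin{equation}\label{eq_hall}
a_n(\Gamma)\leq n\,(n!)^{d-1}.
\end{equation}
An index $n$ subgroup of such a group has at most $(d-1)n+1\leq dn$ generators. If $\Gamma$ is polycyclic, then $a_n(\Gamma)$ is bounded by a polynomial in $n$. See \cite{LS} for these facts. We will also need:

\begin{theorem}[Hall \cite{Hall}, Newman \cite{Newman}]\label{thm_classical}
As $k\to\infty$, we have $a_k(F_2)\sim k\cdot k!$ and
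\[ a_k(\PSL)\sim\big(12\pi e^{1/2}\big)^{-1/2}\,k^{1/2}\exp\left(k^{1/2}+k^{1/3}\right)(k/e)^{k/6}. \]
\end{theorem}

\begin{theorem}[Pyber \cite{Pyber}]\label{thm_pyber}
The number of groups of order $n$ is at most $n^{O((\log n)^2)}$.
\end{theorem}

The next lemma is a version of the argument in \cite[Theorem 3.1]{BP}.

\begin{lemma}\label{lem_extension}
Let $A$ be a polycyclic normal subgroup of a finitely generated group $\Gamma$, and suppose that $a_n(\Gamma/A)\lesssim n^{\alpha n}$ with $\alpha\geq0$. Then the number of index $n$ subgroups of $\Gamma$ that do not contain $A$ is $\lesssim n^{\alpha n/2}$.
\end{lemma}

\begin{proof}
Let $\Gamma$ have $d$ generators and put $t=[A:H\cap A]\geq2$. Then $HA$ has index $n/t$, and so has at most $dn/t$ generators. For each such generator $g$, the set $H\cap gA$ is one of the $t$ cosets of $H\cap A$ in $gA$. These cosets and $H\cap A$ generate $H$. So the number of possible $H$ is at most
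\[ \sum_{t\mid n,\ t\geq2}a_{n/t}(\Gamma/A)\,a_t(A)\,t^{dn/t}\lesssim n^{\alpha n/2}.\qedhere \]
\end{proof}

\subsection{Counting actions by their orbits}\label{sec_orbits}

Given a finite $\Gamma$-set $X$ and $K\leq\Gamma$, we write $c(K)$ for the number of $K$-orbits in $X$. If $K_1\leq K_2$ and $Z\subset\Gamma$, then
\begin{equation}\label{eq_submodular}
0\leq c(\gen{K_1,Z})-c(\gen{K_2,Z})\leq c(K_1)-c(K_2).
\end{equation}
Indeed, the orbits of $K_1$ can be merged into those of $K_2$ by identifying $c(K_1)-c(K_2)$ pairs of points. The same identifications merge the orbits of $\gen{K_1,Z}$ into those of $\gen{K_2,Z}$.

Up to isomorphism, a $\Gamma$-set of size $n$ is determined by a list of subgroups whose indices $\ell_1,\ldots,\ell_s$ add up to $n$. There are at most $2^n$ sequences of indices, and each has $\prod_i\ell_i\leq2^n$. So bounds for transitive actions can be multiplied over the orbits. When doing this, we may also sum over polynomially many values of a parameter on each orbit, at a total cost of $C^n$.

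\begin{lemma}\label{lem_normaliser}
Let $g\in\Gamma$ normalise $K\leq\Gamma$, and let $\rho:K\to S_n$ be a homomorphism. At most $4^nn^s$ extensions of $\rho$ to $\gen{K,g}$ satisfy $c(K)-c(\gen{K,g})=s$.
\end{lemma}

\begin{proof}
The image of $g$ permutes the $k=c(K)$ orbits of $K$, with $k-s$ cycles. Order the orbits. Such a permutation is determined by the $s$ orbits that are not least in their cycle, together with their preimages. This gives at most $2^kk^s$ choices. Since $\rho(g)\rho(h)x=\rho(ghg^{-1})\rho(g)x$ for $h\in K$, it remains to choose the image of one point in each orbit. The number of ways to do that is at most the product of the orbit sizes, which is at most $2^n$.
\end{proof}

\begin{lemma}\label{lem_product}
Let $G_1$ and $G_2$ each have two generators. The number of isomorphism classes of $(G_1\times G_2)$-sets of size $n$ with $c(G_1)+c(G_2)\leq\gamma$ is $\lesssim n^\gamma$.
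\end{lemma}

\begin{proof}
It suffices to treat transitive sets. Let $H$ be a stabiliser, $H_i$ its projection to $G_i$ and $k_i=[G_i:H_i]$. Then $k_1=c(G_2)$ and $k_2=c(G_1)$. By Goursat's lemma, $H$ is the fibre product of epimorphisms from $H_1$ and $H_2$ to a group $Z$ with $k_1k_2|Z|=n$. By \eqref{eq_hall}, there are at most $k_i^{k_i+1}$ choices for $H_i$. There are at most $|Z|^{k_i+1}$ homomorphisms $H_i\to Z$, and $\lesssim1$ choices for $Z$ by Theorem \ref{thm_pyber}. The product of these numbers is $\lesssim n^{k_1+k_2}$.
\end{proof}

\subsection{Braid groups}

The facts in this subsection can be found in \cite{Birman,FM}. We regard $B_m$ as the mapping class group of a disc with $m$ marked points, with standard generators $\sigma_1,\ldots,\sigma_{m-1}$. We let $B_r\leq B_m$ and $P_r\leq P_m$ be the subgroups on the first $r$ strands. The group $B_r$ has two generators. For $r\geq3$, the group $B_r'$ is the kernel of the exponent sum, and it is the normal closure in $B_r$ of any one element $\sigma_i\sigma_{i+1}^{-1}$.

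The group $P_m$ is generated by the elements
\[ A_{ij}=\sigma_{j-1}\cdots\sigma_{i+1}\,\sigma_i^2\,\sigma_{i+1}^{-1}\cdots\sigma_{j-1}^{-1},\qquad 1\leq i<j\leq m. \]
Each $A_{ij}$ is a Dehn twist about a curve enclosing the points $i$ and $j$. The following relations hold for $i<j<k<l$:
\begin{gather}
[A_{ij},A_{kl}]=[A_{il},A_{jk}]=1, \label{eq_R1}\\
A_{ij}A_{ik}A_{jk}=A_{ik}A_{jk}A_{ij}=A_{jk}A_{ij}A_{ik}, \label{eq_R2}\\
[A_{jl},\,A_{jk}^{-1}A_{ik}A_{jk}]=1. \label{eq_R3}
\end{gather}
The kernel of the map that deletes the $i$th strand is generated by the $A_{pq}$ with $i\in\{p,q\}$. The group $U_j=\gen{A_{1j},\ldots,A_{j-1,j}}$ is free of rank $j-1$, and $P_j=U_j\rtimes P_{j-1}$. For $i+1<j$, we have
\begin{equation}\label{eq_artin}
\sigma_i^{-1}A_{ij}\sigma_i=A_{ij}A_{i+1,j}A_{ij}^{-1},\qquad\sigma_i^{-1}A_{i+1,j}\sigma_i=A_{ij},
\end{equation}
and $\sigma_i$ commutes with the other generators of $U_j$.

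The centre of $P_m$ is generated by the twist about the boundary. The quotient by the centre is the pure mapping class group $\Gamma_{m+1}$ of the sphere with marked points $1,\ldots,m,\infty$, and $P_m\simeq\Z\times\Gamma_{m+1}$. We have $\Gamma_4\simeq F_2$ and $\Gamma_3=1$. Let $N_i$ be the kernel of the map $\Gamma_{m+1}\to\Gamma_m$ that forgets the point $i$. Orientation preserving homeomorphisms of the sphere that permute the marked points induce automorphisms of $\Gamma_{m+1}$, and these permute the $N_i$.

\section{Subgroup growth of pure braid groups}\label{sec_pure}

\subsection{The excess of an action}

For $1\leq a\leq j$, let $P_j^a$ be the subgroup generated by the $U_q$ with $q\leq j$ and $q\neq a$. Note that $U_1=P_1=P_0=1$ and $P_j^j=P_{j-1}$. For a finite $P_j$-set $X$, put
\[ d_j^a=c(P_j^a)-c(P_j),\qquad \ex_j(X)=|X|-c(P_j)-\sum_{a=1}^jd_j^a. \]
We call $\ex_j(X)$ the \emph{excess} of $X$. It is additive over orbits.

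\begin{lemma}\label{lem_excess}
We have $\ex_j(X)\geq0$ and, for $j\geq2$,
\[ \ex_j(X)\geq|X|-c(P_{j-1})-c(U_j)+c(P_j). \]
\end{lemma}

\begin{proof}
By \eqref{eq_submodular}, $d_j^a\leq d_a^a=c(P_{a-1})-c(P_a)$. Summing over $a$ gives the first claim. For $a<j$, the group $P_j^a$ contains the normal subgroup $U_j$. So the first claim, applied to the $P_{j-1}$-set of $U_j$-orbits, gives $\sum_{a<j}d_j^a\leq c(U_j)-c(P_j)$. Adding $d_j^j=c(P_{j-1})-c(P_j)$ yields the second claim.
\end{proof}

The excess controls two quantities in opposite directions:

\begin{proposition}\label{prop_count}\leavevmode
\begin{itemize}
\item[(a)] The number of index $n$ subgroups $H\leq P_j$ with $\ex_j(P_j/H)=y$ is $\lesssim n^y$.
\item[(b)] A homomorphism $P_j\to S_n$ of excess $y$ has $\lesssim n^{n-y}$ extensions to $P_{j+1}$.
\end{itemize}
\end{proposition}

\begin{proof}
For an action of $P_b$ on $[n]$, set
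\[ w_b=2c(P_b)+\sum_{a=1}^bd_b^a=n+c(P_b)-\ex_b. \]
Then $0\leq w_b\leq2n$ and $w_1=2n$. We claim that a given action of $P_{b-1}$ has
\begin{equation}\label{eq_step}
\lesssim n^{w_{b-1}-w}
\end{equation}
extensions to $P_b$ with $w_b=w$.

We choose the images of $A_{b-1,b},A_{b-2,b},\ldots,A_{1b}$ in this order. For $a<b$, let
\[ D_a=\gen{P_{b-1},\,A_{pb}\ (a<p<b)},\quad R_a=\gen{P_{b-1}^a,\,A_{pb}\ (a<p<b)},\quad R_a^+=\gen{R_a,A_{ab}}. \]
So $D_{b-1}=P_{b-1}$ and $D_0=P_b$, and the action of $R_a\leq D_a$ is already known when we reach $A_{ab}$.

The element $A_{ab}$ normalises $R_a$. To see this, we go through the generators $A_{pq}$ of $R_a$, none of which has $q=a$.
\begin{itemize}
\item If $q<a$ or $a<p<q<b$, then $A_{pq}$ commutes with $A_{ab}$ by \eqref{eq_R1}.
\item For $a<q<b$, both $A_{aq}$ and $A_{qb}$ lie in $R_a$. By \eqref{eq_R2}, $A_{aq}A_{ab}A_{qb}$ commutes with both of them, so $A_{ab}$ normalises $\gen{A_{aq},A_{qb}}$.
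\item If $p<a<q<b$, we may replace the generator $A_{pq}$ by $A_{aq}^{-1}A_{pq}A_{aq}$, which commutes with $A_{ab}$ by \eqref{eq_R3}.
\end{itemize}

Two applications of \eqref{eq_submodular} give $c(R_a)-c(D_a)\leq d_{b-1}^a$ and $c(R_a^+)-c(D_{a-1})\geq d_b^a$. Hence the numbers $s_a=c(R_a)-c(R_a^+)$ satisfy
\[ s_a\leq c(D_a)-c(D_{a-1})+d_{b-1}^a-d_b^a. \]
Summing, and using $d_b^b=c(P_{b-1})-c(P_b)$, we find $\sum_{a<b}s_a\leq w_{b-1}-w_b$. There are at most $n^{b-1}$ sequences $(s_a)_a$. By Lemma \ref{lem_normaliser}, each is realised by $\lesssim n^{\sum_a s_a}$ extensions. This proves \eqref{eq_step}.

By induction, $\lesssim n^{2n-w}$ homomorphisms $P_j\to S_n$ have $w_j=w$. A transitive action of excess $y$ has $2n-w_j=n-1+y$, and dividing by $(n-1)!$ gives (a). For (b), note that $w_{j+1}\geq2c(P_{j+1})+d_{j+1}^{j+1}\geq c(P_j)$. So the exponent in \eqref{eq_step}, for $b=j+1$, is at most $w_j-c(P_j)=n-y$.
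\end{proof}

\subsection{The central twist}

From here to the end of the proof of Proposition \ref{prop_gap}, let $m\geq4$. Let $T$ be the twist about the boundary of the disc containing the first $m-1$ points, which generates the centre of $P_{m-1}$. When $T$ acts non-trivially, the exponent in Proposition \ref{prop_count}(a) can be halved.

\begin{lemma}\label{lem_half}
The number of index $n$ subgroups $H\leq P_{m-1}$ with $T\notin H$ and $\ex_{m-1}(P_{m-1}/H)=y$ is $\lesssim n^{y/2}$.
\end{lemma}

\begin{proof}
Write $j=m-1$, $\widehat H=H\gen T$ and $t=[\widehat H:H]\geq2$. The map $P_j/H\to P_j/\widehat H$ is $t$-to-one, so it divides the number of orbits of any subgroup by at most $t$. A transitive set $X$ has excess $|X|+j-1-\sum_ac(P_j^a)$. Therefore
\[ \ex_j(P_j/\widehat H)\leq\frac{y+1-j}t+j-1\leq\frac y2+j. \]
By Proposition \ref{prop_count}(a), there are $\lesssim n^{y/2}$ choices for $\widehat H$. The group $\widehat H$ has $O(n/t)$ generators and $H$ is the kernel of a homomorphism $\widehat H\to\Z/t$. This leaves $t^{O(n/t)}\lesssim1$ choices for $H$.
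\end{proof}

Call a point of a $P_{m-1}$-set \emph{bad} if it is moved by each of $T$, $P_{m-2}$ and $U_{m-1}$.

\begin{proposition}\label{prop_bad}
The number of homomorphisms $P_m\to S_n$ with at least $\beta$ bad points is $\lesssim n^{2n-\beta/8}$.
\end{proposition}

\begin{proof}
We first show that a $P_{m-1}$-orbit $O$ with $\beta_O\geq1$ bad points has excess at least $\beta_O/4$. The normal subgroup $U_{m-1}$ has $u$ orbits in $O$, all of the same size $t\geq2$. Since $P_{m-1}=U_{m-1}P_{m-2}$, every $P_{m-2}$-orbit in $O$ meets all of them, so $c(P_{m-2})\leq t$ on $O$. We now use Lemma \ref{lem_excess}. If $u\geq2$, the excess is at least $(t-1)(u-1)\geq|O|/4$. If $u=1$, it is at least $|O|-c(P_{m-2})\geq\beta_O/2$.

Now consider an action of $P_{m-1}$ on $[n]$ with at least $\beta$ bad points. Let $y$ be its excess, and $y_T$ the excess of the support of $T$, which is a union of orbits. We have just seen that $y_T\geq\beta/4$. Apply Lemma \ref{lem_half} to the orbits in the support and Proposition \ref{prop_count}(a) to the others. This shows that, for given $y$ and $y_T$, there are $\lesssim n^{y-y_T/2}$ isomorphism classes of such actions. Each class contains at most $n!$ actions, and each action has $\lesssim n^{n-y}$ extensions to $P_m$ by Proposition \ref{prop_count}(b). The product is $\lesssim n^{2n-\beta/8}$.
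\end{proof}

\subsection{Proof of Theorem \ref{thm_pure}}

We keep the same notation for the images of $T$, $P_j$, $U_j$ and $A_{ij}$ in $\Gamma_{m+1}$. The symmetry between the $m+1$ marked points will provide the bad points.

\begin{lemma}\label{lem_symmetry}
There is a finite set $\mathcal F\subset\mathrm{Aut}(\Gamma_{m+1})$ with the following property. If $H\leq\Gamma_{m+1}$ contains none of the $N_i$, then for some $\varphi\in\mathcal F$, the group $\varphi(H)$ contains none of $\gen T$, $P_{m-2}$ and $U_{m-1}$.
\end{lemma}

\begin{proof}
We replace $H$ by its image under at most three homeomorphisms of the sphere, each taken from a finite list that does not depend on $H$. This preserves the hypothesis.

In $\Gamma_{m+1}$, the element $T$ is the twist about a curve $\gamma$ that encloses $m$ and $\infty$. As $H$ is a proper subgroup, it misses some $A_{pq}$. After a first homeomorphism, we have $T\notin H$.

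Since $T\in P_{m-1}$, the group $H$ misses some $A_{pq}$ with $q\leq m-1$. Conjugating by an element of $B_{m-1}$, which commutes with $T$, we get $T\notin H$ and $A_{12}\notin H$. Because $m\geq4$, we have $A_{12}\in P_{m-2}$.

If $U_{m-1}\not\leq H$ we are done. Otherwise $A_{m-1,m}\notin H$, because $N_{m-1}=\gen{U_{m-1},A_{m-1,m}}$. Let $\gamma'$ be the curve that defines $A_{12}$. It is disjoint from $\gamma$ and from the curve that defines $A_{m-1,m}$. Apply a homeomorphism that fixes the point $m-1$ and exchanges the two discs with two marked points bounded by $\gamma$ and $\gamma'$. It exchanges $T$ and $A_{12}$. It sends $A_{m-1,m}$ to the twist about a curve that is disjoint from $\gamma$ and encloses just $m-1$ and one of the points $1,2$. This twist lies in $P_{m-1}$ and dies when the strand $m-1$ is deleted, so it lies in $U_{m-1}$.
\end{proof}

\begin{proposition}\label{prop_gap}
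There is an $\eta>0$ such that the number of index $n$ subgroups of $\Gamma_{m+1}$ that contain none of the $N_i$ is $\lesssim n^{(1-\eta)n}$.
\end{proposition}

\begin{proof}
Let $\rho:\Gamma_{m+1}\to S_n$ be the transitive action given by such a subgroup. The $N_i$ are normal, so no point stabiliser contains one of them. By Lemma \ref{lem_symmetry}, every point is bad for one of the actions $\rho\circ\varphi^{-1}$ with $\varphi\in\mathcal F$. So one of these actions has at least $n/|\mathcal F|$ bad points. Apply Proposition \ref{prop_bad} and divide by $(n-1)!$ to get the claim with $\eta=1/(8|\mathcal F|)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_pure}]
A subgroup of $\Gamma_{m+1}$ that contains $N_i$ is pulled back from $\Gamma_m$. By Proposition \ref{prop_gap} and induction on $m$, there is an $\eta>0$ such that all but $\lesssim n^{(1-\eta)n}$ index $n$ subgroups of $\Gamma_{m+1}$ are pulled back from $\Gamma_4$ by forgetting points. In particular, $a_n(\Gamma_{m+1})\lesssim n^n$. By Lemma \ref{lem_extension}, $\lesssim n^{n/2}$ index $n$ subgroups of $P_m$ fail to contain the centre. This proves the first statement.

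Suppose that $i\in S\setminus S'$. Then $N_i$ dies under $\Phi_{S'}$, while it surjects onto $\Gamma_4$ under $\Phi_S$, because $\Gamma_3=1$. So $L_SL_{S'}=P_m$, and no proper subgroup contains two of the $L_S$. Thus
\[ a_n(P_m)=\binom{m+1}4a_n(F_2)+O\big((n!)^{1-\varepsilon}\big), \]
and Theorem \ref{thm_classical} finishes the proof.
\end{proof}

\section{Subgroup growth of braid groups}\label{sec_braid}

\subsection{The subgroups $M_I$}

The half twists with both ends in $I$ form a single conjugacy class of $W_I$. Moreover, $gM_Ig^{-1}=M_{gI}$ for $g\in B_m$. So to understand $M_I$, we may take $I=[r]$. We assume $4\leq r\leq m$.

For $h>r$, let $V_h$ be the free group on $A_{1h},\ldots,A_{rh}$, and let $K_h$ be the kernel of the map $V_h\to\Z$ that sends each of these generators to $1$. By \eqref{eq_artin}, $B_r$ normalises both groups and acts trivially on $V_h/K_h$. Let $\mathcal O_h$ be the set of $B_r$-conjugates of $A_{2h}^{-1}A_{1h}$. Since $\sigma_3$ commutes with this element, $\mathcal O_h$ is a single orbit under conjugation by $B_r'$.

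\begin{lemma}\label{lem_hurwitz}
Fix $h>r$ and write $x_i=A_{ih}$.
\begin{itemize}
\item[(a)] If $v=x_{l_1}\cdots x_{l_s}$ with $i+1<l_1<\cdots<l_s\leq r$, where $s\geq0$, then $v^{-1}x_{i+1}^{-1}x_iv\in\mathcal O_h$.
\item[(b)] The set $\mathcal O_h$ generates $K_h$.
\end{itemize}
\end{lemma}

\begin{proof}
Call a tuple \emph{admissible} if it is a $B_r$-conjugate of $(x_1,\ldots,x_r)$. By \eqref{eq_artin}, these are the tuples obtained from it by the moves
\[ (u,u')\mapsto(uu'u^{-1},u)\qquad\text{and}\qquad(u,u')\mapsto(u',u'^{-1}uu') \]
on adjacent entries. The second move carries an entry to the left without changing it. So if $u$ comes before $u'$ in an admissible tuple, we can bring the pair $(u,u')$ to the front, and $u'^{-1}u\in\mathcal O_h$. Applying the first move to this pair shows that $u'u^{-1}\in\mathcal O_h$ as well.

For (a), carry the pair $(x_i,x_{i+1})$ to the right. On passing $x_l$, we can either leave both of its entries unchanged or replace each entry $u$ by $x_l^{-1}ux_l$. Take the second option exactly for $l=l_1,\ldots,l_s$.

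For (b), let $L=\gen{\mathcal O_h}\leq K_h$. All entries of an admissible tuple lie in one left coset of $L$, and in one right coset. Each move retains an entry, so every entry of every admissible tuple lies in $x_1L\cap Lx_1$. Now $x_3^{-1}(x_2^{-1}x_1)x_3\in\mathcal O_h$ by (a). Carrying $(x_2,x_3)$ to the left past $x_1$ with the first move shows that $x_1(x_3^{-1}x_2)x_1^{-1}\in\mathcal O_h$. As $B_r$ is transitive on $\mathcal O_h$, for every $z\in\mathcal O_h$ there are $u\in x_1L$ and $u'\in Lx_1$ with $u^{-1}zu\in L$ and $u'zu'^{-1}\in L$. Hence $x_1$ normalises $L$. Since every $x_i$ lies in $x_1L$, the group $L$ is normal in $V_h$ with quotient generated by $x_1$. So $L=K_h$.
\end{proof}

\begin{lemma}\label{lem_generators}
The group $M_{[r]}$ is generated by $B_r'$ and the groups $K_h$, $h>r$. The quotient $W_{[r]}/M_{[r]}$ is an extension of $B_{m-r}$ by $\Z^{m-r+1}$.
\end{lemma}

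\begin{proof}
Let $E$ be the group generated by $B_r'$ and the $K_h$. Let $G$ be the kernel of the map $W_{[r]}\to B_{m-r}$ that deletes the first $r$ strands. It is generated by $B_r$ and the $V_h$.

We first show that $E$ is normal in $G$. It is normalised by $B_r$, so let $f\in V_h$. Conjugation by $f$ preserves $K_h$ and maps $B_r'$ into $K_hB_r'$. By Lemma \ref{lem_hurwitz}, $E$ is generated by $B_r'$ and the elements $z_k=A_{3k}^{-1}A_{2k}$, $k>r$. So it remains to conjugate $z_k$ for $k\neq h$. By \eqref{eq_R1}, $z_k$ commutes with $A_{1h}$ if $h>k$, and with $A_{4h}$ if $h<k$. In both cases we can write $f=\kappa f'$, where $\kappa\in K_h$ and $f'$ commutes with $z_k$. Then $fz_kf^{-1}=\kappa z_k\kappa^{-1}\in E$, as required.

The quotient $G/E$ is generated by $\sigma_1$ and one arbitrarily chosen $A_{ih}$ for each $h>r$. By \eqref{eq_R1} and \eqref{eq_artin}, it is abelian. The exponent sum of the braid formed by the first $r$ strands, and the total linking numbers of these strands with each of the others, show that $G/E\simeq\Z^{m-r+1}$.

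We have $W_{[r]}=G\cdot\gen{\sigma_{r+1},\ldots,\sigma_{m-1}}$, and the second factor commutes with $\sigma_1$. So every half twist with both ends in $[r]$ is conjugate to $\sigma_1$ in $G$, and $M_{[r]}\leq G'\leq E$. Conversely, $\sigma_1$ is central in $W_{[r]}/M_{[r]}$. So $M_{[r]}$ contains $B_r'$ and the elements $A_{2h}^{-1}A_{1h}=A_{2h}^{-1}\sigma_1^{-1}A_{2h}\sigma_1$. Thus $M_{[r]}=E$.
\end{proof}

\begin{lemma}\label{lem_union}
If $|I\cap J|\geq2$, then $\gen{M_I,M_J}=M_{I\cup J}$.
\end{lemma}

\begin{proof}
Let $M=\gen{M_I,M_J}\leq M_{I\cup J}$ and let $\tau$ be a half twist with both ends in $I\cap J$. Then $\tau$ normalises $M$, and $M\tau$ contains all half twists with both ends in $I$ or both ends in $J$. Consider an arc from $I\setminus J$ to $J\setminus I$. Enclose it in a disc that contains exactly one further marked point, chosen in $I\cap J$. In the braid group of this disc, the half twist along our arc is $\sigma\sigma'\sigma^{-1}$, where $\sigma$ and $\sigma'$ are half twists along arcs joining the third point to its two ends. So it also lies in $M\tau$.
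\end{proof}

\subsection{Fixed points of $B_r'$}

A point that is fixed by $B_r'$ but not by $M_{[r]}$ has exponentially many translates that can be told apart. This gives:

\begin{proposition}\label{prop_fixed}
Let $X$ be a finite $B_m$-set in which $M_{[r]}$ has no fixed point. Then $B_r'$ fixes at most $m\,2^{1-\lfloor r/2\rfloor}|X|$ points.
\end{proposition}

\begin{proof}
For $h>r$, let $Z_h$ be the set of points fixed by $B_r'$ and moved by $K_h$. By Lemma \ref{lem_generators}, these sets cover the fixed points of $B_r'$. So it suffices to prove that $|Z_h|\leq2^{-s}|X|$, where $s=\lfloor r/2\rfloor-1$.

No element of $\mathcal O_h$ fixes a point $y\in Z_h$. Otherwise all its $B_r'$-conjugates would fix $y$, and these generate $K_h$ by Lemma \ref{lem_hurwitz}(b).

Write $x_i=A_{ih}$. For $j\in[s]$ and $J\subset[s]$, put
\[ \tau_j=\sigma_{2j-1}^{-1}\sigma_{2s+1}\in B_r',\qquad g_J=\prod_{j\in J}x_{2j}, \]
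where the product is taken in increasing order. By \eqref{eq_artin}, $\tau_jx_{2j}\tau_j^{-1}=x_{2j-1}$, and $\tau_j$ commutes with $x_{2i}$ for all other $i\in[s]$.

Let $y\in Z_h$. If $j\notin J$, then $\tau_j$ commutes with $g_J$, so it fixes $g_Jy$. If $j\in J$, write $g_J=u\,x_{2j}\,v$. Then $\tau_jg_Jy=u\,x_{2j-1}\,v\,y$. This equals $g_Jy$ only if $v^{-1}x_{2j}^{-1}x_{2j-1}v$ fixes $y$, which is impossible by Lemma \ref{lem_hurwitz}(a).

So $J$ is exactly the set of $j$ for which $\tau_j$ moves $g_Jy$. Hence the $2^s$ sets $g_JZ_h$ are pairwise disjoint.
\end{proof}

\subsection{A dichotomy}

To pass from fixed points to orbits, we show that every small orbit contains a fixed point of a smaller braid group's commutator subgroup.

\begin{lemma}\label{lem_smallorbit}
Let $\nu\geq1$, $r\geq3$ and $q\geq r+3(\nu-1)$. If $Y$ is a transitive $B_q$-set with $|Y|<2^{2\nu/3}$, then $B_r'$ fixes a point of $Y$.
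\end{lemma}

\begin{proof}
For $i\in[\nu]$, let $\Theta_i=\gen{\sigma_{q-3i+1},\sigma_{q-3i+2}}\simeq B_3$. These groups commute with each other. Let $Y_\mu$ be the set of points moved by each of $\Theta_1',\ldots,\Theta_\mu'$, so that $Y_0=Y$. Take the largest $\mu\leq\nu$ for which $Y_\mu\neq\emptyset$.

Suppose that $\mu<\nu$. The set $Y_\mu$ is invariant under $B_{q-3\mu}$, and is fixed pointwise by $\Theta_{\mu+1}'\leq B_{q-3\mu}$. So it is fixed pointwise by the normal closure $B_{q-3\mu}'$, which contains $B_r'$.

It remains to rule out $\mu=\nu$. Let $O$ be the orbit of a point of $Y_\nu$ under $\Theta_1\times\cdots\times\Theta_\nu$. Each $\Theta_i$ acts on $O$ as a non-abelian group. Choose a minimal set $J\subset[\nu]$ for which $\prod_{i\in J}\Theta_i$ is transitive on $O$, and adjoin these factors one at a time. The partial products are normal, so at each stage the orbits have equal size. By minimality they grow at each stage, so $|O|\geq2^{|J|}$.

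The other factors centralise a transitive group, so the permutation group they generate acts freely on $O$. Each of them meets the product of the previous ones inside its own centre, which has index at least $4$. So $|O|\geq4^{\nu-|J|}$. The two bounds give $|O|^3\geq4^\nu$, which contradicts $|Y|<2^{2\nu/3}$.
\end{proof}

\begin{proposition}\label{prop_dichotomy}
Let $m\geq600$ and let $H\leq B_m$ have index $n$. Then at least one of the following holds:
\begin{itemize}
\item[(i)] $M_I\leq H\leq W_I$ for some $I$ with $|I|>5m/6$;
\item[(ii)] $[H:H\cap W_I]\leq6$ for some $I$ with $[B_m:W_I]\geq2^{m/6}$;
\item[(iii)] the group $B_{\lfloor m/2\rfloor-1}$ has at most $2^{-m/16}\,n$ orbits in $B_m/H$.
\end{itemize}
\end{proposition}

\begin{proof}
First suppose that $H$ contains some $M_I$ with $|I|\geq m/6$, and take $|I|$ as large as possible. The group $H$ permutes the sets $J$ with $|J|=|I|$ and $M_J\leq H$. By Lemma \ref{lem_union}, two distinct such sets share at most one point. If $|I|>5m/6$, there is only one of them, and (i) holds. Otherwise there are at most six, since seven would cover at least $7m/6-21>m$ points. Moreover, $[B_m:W_I]=\binom m{|I|}\geq2^{m/6}$ in this case. So (ii) holds.

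Now suppose that $H$ contains no such $M_I$. Put
\[ r=\lceil m/6\rceil,\qquad\nu=\lfloor m/9\rfloor,\qquad q=\lfloor m/2\rfloor-1\geq r+3(\nu-1). \]
Then $M_{[r]}$ has no fixed point in $B_m/H$. At most $2^{-2\nu/3}n$ orbits of $B_q$ have size $2^{2\nu/3}$ or more. By Lemma \ref{lem_smallorbit}, each of the others contains a fixed point of $B_r'$. So Proposition \ref{prop_fixed} gives
\[ \frac{c(B_q)}n\leq2^{-2\nu/3}+m\,2^{1-\lfloor r/2\rfloor}\leq\left(2\cdot2^{-5m/432}+3m\cdot2^{-m/48}\right)2^{-m/16}. \]
The factor in brackets is less than $1/2$ at $m=600$ and decreases from there on. So (iii) holds.
\end{proof}

\subsection{Proofs of Theorems \ref{thm_braid} and \ref{thm_small}}

Note that in case (i), the set $I$ is the largest orbit of $H$ on the marked points. In particular, it is unique.

\begin{proof}[Proof of Theorem \ref{thm_small}]
Case (ii) forces $n\geq2^{m/6}/6>2^{m/16}$, and case (iii) forces $n\geq2^{m/16}$. So (i) holds. For each of the $\binom mj$ sets $I$ of size $m-j$, the index $n$ subgroups of $B_m$ between $M_I$ and $W_I$ correspond to the subgroups of index $n/\binom mj$ in $Q_j$.
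\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_braid}]
We go through the cases of Proposition \ref{prop_dichotomy} and show that each contains $\lesssim n^{n/(12N)}$ exceptional subgroups.

\medskip\noindent\emph{Case (iii).} Let $p=\lfloor m/2\rfloor$ and $\delta=2^{-m/16}$. The group $B_m$ is generated by $\sigma_p$ and the commuting subgroups
\[ G_1=\gen{\sigma_1,\ldots,\sigma_{p-1}},\qquad G_2=\gen{\sigma_{p+1},\ldots,\sigma_{m-1}}. \]
Each $G_i$ contains a conjugate of $B_{p-1}$, so it has at most $\delta n$ orbits. By Lemma \ref{lem_product}, there are $\lesssim n!\,n^{2\delta n}$ choices for the action of $G_1\times G_2$ on $[n]$. The element $\sigma_p$ commutes with $B_{p-1}$. By Lemma \ref{lem_normaliser}, there are then $\lesssim n^{\delta n}$ choices for its image. This gives $\lesssim n^{3\delta n}$ subgroups, and $3\delta\leq1/(12N)$ for $m\geq600$.

\medskip\noindent\emph{Case (ii), and case (i) with $|I|\leq m-4$.} Let $H_0=H\cap W_I$. Since $2^{m/6}/6\geq\binom m4$, in both situations we have $[W_I:H_0]\leq n/\binom m4$. The group $W_{[r]}$ is generated by $B_r$, by $\gen{\sigma_{r+1},\ldots,\sigma_{m-1}}$ and by $\sigma_r^2$. So $W_I$ has five generators. By \eqref{eq_hall}, there are $\lesssim n^{4n/\binom m4}$ choices for $I$ and $H_0$. Because $[H:H_0]\leq6$, the group $H$ is generated by $H_0$ and at most two of its cosets, of which there are at most $6n$. Finally,
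\[ \frac4{\binom m4}=\frac{16}{(m-3)N}\leq\frac1{12N}. \]

\medskip\noindent\emph{Case (i) with $|I|\geq m-2$.} The groups $Q_0$, $Q_1$ and $Q_2$ are polycyclic by Lemma \ref{lem_generators}. So there are only polynomially many such subgroups.

\medskip\noindent\emph{Case (i) with $|I|=m-3$.} Here $H/M_I$ has index $k=n/N$ in $Q_3$. The normal subgroup $L_I/M_I$ of $Q_3$ is an extension of the centre of $B_3$ by $\Z^4$, so it is polycyclic. The quotient is $\PSL$. By Lemma \ref{lem_extension} and Theorem \ref{thm_classical}, the number of these $H$ that do not contain $L_I$ is $\lesssim k^{k/12}\leq n^{n/(12N)}$.

\medskip
This proves the first statement. Each of the $N$ sets $I$ of size $m-3$ accounts for exactly $a_k(\PSL)$ subgroups of index $Nk$ between $L_I$ and $W_I$, and no subgroup arises twice. Hence
\[ a_{Nk}(B_m)=N\cdot a_k(\PSL)+O\big(C^kk^{k/12}\big) \]
for some $C>0$. The asymptotic formula now follows from Theorem \ref{thm_classical}. It gives the limit for $s_n(B_m)$, since $6N=m(m-1)(m-2)$ and the remaining indices contribute only exceptional subgroups.
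\end{proof}

\section{Random subgroups and covers}\label{sec_random}

We now transfer statistics from the two free products, as Baker and Petri do for torus knot groups. The input is the following case of their work.

\begin{theorem}[{\cite[Theorem 1.4(b)]{BP}}]\label{thm_BP}
A uniformly random index $k$ subgroup of $F_2$, or of $\PSL$, converges as an IRS to the trivial subgroup as $k\to\infty$. Equivalently, for each $g\neq1$, the expected number of cosets fixed by $g$ is $o(k)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm_random}]
In (a), Theorem \ref{thm_pure} and its proof show that the law of $H_n$ is within $o(1)$, in total variation, of the law of $\Phi_S^{-1}(\Lambda)$. Here $S$ is uniformly random and $\Lambda\leq F_2$ is an independent uniformly random subgroup of index $n$. In (b), the same holds with $\Psi_I^{-1}(\Lambda)$, where $\Lambda\leq\PSL$ has index $k=n/\binom m3$. Taking preimages is continuous on the space of subgroups. So both IRS limits follow from Theorem \ref{thm_BP}.

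For the Betti numbers in (a), recall that $P_m\simeq\Z\times\Gamma_{m+1}$. After an automorphism, we may thus assume that $S=\{1,2,3,\infty\}$. Then
\[ \Phi_S^{-1}(\Lambda)\simeq U_m\rtimes\big(U_{m-1}\rtimes\cdots\rtimes\big(U_4\rtimes(\Z\times F_{n+1})\big)\big). \]
By \eqref{eq_artin}, $P_{j-1}$ acts trivially on $H_1(U_j)$. The spectral sequence of each extension therefore has two rows with trivial coefficients, and it degenerates because the extension splits (compare \cite{FR}). So $U_j$ multiplies the Poincar\'e polynomial by $1+(j-1)t$, which gives the formula.

In (b), the group $L_I$ is finitely generated. So $b_1(\Psi_I^{-1}(\Lambda))=b_1(\Lambda)+O(1)$. Let $f_2$ and $f_3$ be the numbers of cosets of $\Lambda$ fixed by the generators of order $2$ and $3$. The quotient of the Bass--Serre tree by $\Lambda$ has $k$ edges and $(k+f_2)/2+(k+2f_3)/3$ vertices. Hence
\[ b_1(\Lambda)=1+\frac k6-\frac{f_2}2-\frac{2f_3}3. \]
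By Theorem \ref{thm_BP}, $b_1(\Lambda)/k\to1/6$ in probability, and the result follows.
\end{proof}

\end{document}
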